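\documentclass{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\io}{\int_\Omega}
\newcommand{\half}{\tfrac12}
\newcommand{\nin}{n^{\mathrm{in}}}
\newcommand{\Tin}{T^{\mathrm{in}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
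\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\dive}{div}

\begin{document}

\begin{center}
{\LARGE\textbf{Weak solutions, weak-strong uniqueness and\\[1mm]
Fourier's law for the Peierls--Boltzmann equation}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
We derive Fourier's law, for temperature profiles of arbitrary size, from the
nonlinear Peierls--Boltzmann equation for three-phonon collisions in a pinned
crystal. The entropy of this equation grows only logarithmically and gives no
uniform integrability. For every datum of finite energy we construct a global
weak solution, defined by a logarithmic inequality with an energy defect, and we
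prove weak-strong uniqueness. We then let the Knudsen number $\eps$ go to zero.
In dimension at most three, a local equilibrium with any smooth positive
temperature generates a global bounded solution when $\eps$ is small. This
solution follows the quasilinear heat equation up to an error of order $\eps$,
uniformly in time. If an arbitrarily weak elastic scattering is added, the
solutions we construct converge for all data that approach such a local
equilibrium in $L^1$. The hypotheses are verified for an explicit
three-dimensional crystal.

\vskip3mm
\noindent{\bf Key words:} phonon Boltzmann equation, weak solutions,
weak-strong uniqueness, relative energy, diffusive limit, Fourier's law.

\vskip3mm
\noindent{\bf AMS (MOS) Subject Classification:} 35Q20, 35D30, 35B25, 82C40.
\end{abstract}

\section{Introduction}

The subject of this paper is the Peierls--Boltzmann equation in diffusive scaling,
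\begin{subequations}\label{eq}
\begin{equation}\label{eq:1}
 \partial_t n+\frac1\eps\, v(k)\cdot\nabla_x n=\frac1{\eps^2}\,\cC(n),\qquad
 \cC(n):=Q(n)+\gamma(\Pi n-n),
\end{equation}
posed in $(0,\infty)\times\TT^d\times K$, together with the initial condition
\begin{equation}
 n(0)=\nin\quad\text{in }\TT^d\times K .
\end{equation}
\end{subequations}
The unknown $n(t,x,k)\ge0$ counts the phonons at the point
$x\in\TT^d=(\R/2\pi\mathbb Z)^d$ in the mode $k=(a,p)\in K:=\{1,\dots,B\}\times\TT^d$,
where $a$ is the branch and $p$ the wave vector. A mode has frequency $\omega(k)$
and velocity $v=\nabla_p\omega$, and $\eps$ is the Knudsen number. The operator
$Q$ describes the splitting of one phonon into two and the reverse process.
With $\phi_i:=\phi(k_i)$, it is defined by
\begin{equation}\label{defQ}
 \int_K\phi\,Q(n)\de k=\int_{K^3}\big(n_1n_2-n_0(1+n_1+n_2)\big)
 (\phi_0-\phi_1-\phi_2)\de\Lambda .
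\end{equation}
For a crystal with cubic coupling $\Psi$, the measure $\Lambda$ is
\[
 \mathrm d\Lambda=|\Psi|^2\,\delta(\omega_0-\omega_1-\omega_2)\,
 \delta(p_0-p_1-p_2)\de k_0\de k_1\de k_2 ,
\]
wave vectors being added on the torus. Finally, $\Pi$ is the conditional
expectation given $\omega$. The last term in \eqref{eq:1} thus models elastic
scattering by defects at a rate $\gamma\ge0$, and $\gamma=0$ is the pure crystal.

Collisions conserve the energy $\int\omega n$ and increase the entropy
$\int s(n)$, where
\[
 s(y):=(1+y)\ln(1+y)-y\ln y .
\]
They leave invariant the Planck distributions $M_T:=(e^{\omega/T}-1)^{-1}$.
Peierls~\cite{Peierls} introduced the equation in 1929 to explain heat conduction
in insulators. His theory predicts that, as $\eps\to0$, the solution approaches
$M_{T(t,x)}$ and the heat flux obeys Fourier's law,
\[
 J(n):=\frac1\eps\int_K\omega\,v\,n\de k\ \longrightarrow\ -\kappa(T)\nabla T .
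\]
The temperature then solves
\begin{equation}\label{heat}
 \partial_te(T)=\dive(\kappa(T)\nabla T),\qquad T(0)=\Tin .
\end{equation}
Here, with $\cL_T:=-\cC'(M_T)$ denoting the linearized collision operator,
\begin{equation}\label{kappa}
 e(T):=\int_K\omega M_T\de k,\qquad
 \kappa_{ij}(T):=\int_K\omega\,v_i\,\cL_T^{-1}(v_j\,\partial_TM_T)\de k .
\end{equation}
Justifying this limit is the kinetic half of the problem of deriving Fourier's
law from lattice dynamics, for which we refer to \cite{BLR,Spohn}.

We recall what is known. Bounded data give a unique solution for a short time,
as noted by Spohn \cite{SpohnMicro} for the classical version of the equation.
The closest result to ours is due to Bricmont and Kupiainen \cite{BK}. For the
classical four-phonon equation of a pinned lattice, they proved global existence,
Fourier's law and convergence to a nonlinear diffusion system, under the
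assumption that the datum is a small perturbation of a constant equilibrium.
For oscillator chains, a fractional diffusion limit of the linearized equation
was obtained in \cite{MM}, and hydrodynamic limits are discussed in the recent
review \cite{GLM}. Perturbative results for spatially inhomogeneous four-wave
equations can be found in \cite{Amp,Xiang}. The large-data theory of three-wave
equations concerns spatially homogeneous, and mostly isotropic, solutions; see
\cite{SofferTran,ST25,ST26}. As far as we know, two questions were open for
\eqref{eq}: whether large data generate global solutions in any sense compatible
with uniqueness of regular solutions, and whether \eqref{heat} can be derived
when the temperature is not close to a constant.

We answer both. Theorems~\ref{thm:global} and~\ref{thm:ws} give global weak
solutions for all data of finite energy, together with weak-strong uniqueness.
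Theorem~\ref{thm:pure} derives Fourier's law for the pure crystal from a local
equilibrium with an arbitrary smooth positive temperature, with an error that is
uniform on $[0,\infty)$. Theorem~\ref{thm:rough} shows that, for small
$\gamma>0$, closeness to the local equilibrium in $L^1$ is enough, so that the
data may be unbounded and may contain vacuum.

Some restrictions should be stated at once. For general data we do not prove that
the energy defect of our weak solutions vanishes, so they are weaker than
renormalized solutions in the sense of \cite{DL}. We do not treat the diffusive
limit for $L^1$ data when $\gamma=0$, although $\gamma$ may tend to zero with
$\eps$ (Corollary~\ref{cor}). The crystal is pinned, that is, $\min\omega>0$.
The elastic rate is constant, whereas the rate computed in \cite{Spohn} for
isotope disorder is proportional to the density of states.

The main obstacle is that $s(y)\sim\ln y$ for large $y$, so that nothing prevents
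the energy from concentrating and the method of \cite{DL} does not apply. Our
existence proof rests on the fact that the production of $\ln(n+\half)$ is a
\emph{convex} function of $\ln(n+\half)$, up to a term which is linear in $n$.
This leads to a logarithmic inequality which is stable under weak convergence.
Logarithmic supersolutions combined with a mass bound were used in chemotaxis by
Winkler \cite{Winkler}, and convexification by a multiple of the energy is the
principle of energy-variational solutions \cite{EL}. For weak-strong uniqueness
we use the relative energy and the test function of \cite{HLP} and
\cite[Sec.~6]{LRS}.

For the diffusive limit we combine a Hilbert expansion \cite{Caflisch} with the
relative entropy method \cite{Yau,SR}. As in \cite{FN}, we put the temperature in
front of the entropy rather than its inverse in front of the energy. Only the
total energy then enters, and no local energy balance is needed. The central
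estimate is Proposition~\ref{prop:key}: the error term of order $\eps^{-1}$ is odd
under $p\mapsto-p$, and for this reason it can be absorbed by the dissipation,
however large the solution is. When $\gamma=0$ we add an $L^2$--$L^\infty$
argument in the manner of \cite{GJJ}.

\medskip
\noindent{\bf Plan of the paper.} Section~\ref{sec:main} contains the hypotheses
and the statements, and Section~\ref{sec:pre} the properties of the collision
operator. Weak solutions are constructed in Section~\ref{sec:global}, and
weak-strong uniqueness is shown in Section~\ref{sec:ws}. Section~\ref{sec:limit}
deals with the diffusive limit. In Section~\ref{sec:ex} we check the hypotheses
for a concrete lattice.

\section{Assumptions and main results}\label{sec:main}

\subsection{Notation}

The measures $\mathrm dx$ and $\mathrm dk$ have total mass one. We set
$\Omega:=\TT^d\times K$, omit $\mathrm dx\,\mathrm dk$ in integrals over $\Omega$,
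and write $\|\cdot\|$ and $\|\cdot\|_K$ for the norms of $L^2(\Omega)$ and
$L^2(K)$. The norm $\|\cdot\|_\infty$ is taken at fixed time. For $k=(a,p)$ we put
$-k:=(a,-p)$ and $\bar\phi(k):=\phi(-k)$. The words \emph{even} and \emph{odd}
refer to this reflection.

Let $\cT:=\partial_t+\eps^{-1}v\cdot\nabla_x$, and let $X_\tau$ be the space of
functions $f$ with $f,\cT f\in L^\infty((0,\tau)\times\Omega)$. Such functions are
Lipschitz along characteristics. Hence they have a trace at every time, they obey
the chain rule, and $\frac{\mathrm d}{\mathrm dt}\io f=\io\cT f$. Finally, we set
$\ell(y):=\ln(y+\half)$ and
\[
 r_\sigma(y|g):=y-g-\frac{\sigma(y)-\sigma(g)}{\sigma'(g)}\ge0,
 \qquad \sigma\in\{\ell,s\}.
\]

\subsection{Weak solutions}

The following is assumed throughout.

\begin{hypothesis}\label{hyp:1}
We have $\eps\in(0,1]$ and $\gamma\in[0,1]$. The function $\omega\in C^1(K)$ is
even and $\omega\ge\omega_*>0$. The nonnegative measure $\Lambda$ is carried by
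$\{\omega_0=\omega_1+\omega_2\}$ and is invariant under
$(k_0,k_1,k_2)\mapsto(-k_0,-k_1,-k_2)$. Its three marginals are bounded by
$\Lambda_*\,\mathrm dk$. The datum satisfies $0\le\nin\in L^1(\Omega)$, and
$E:=\io\omega\nin$.
\end{hypothesis}

Disintegrating $\Lambda$ with respect to each variable, we can write
$\cC(y)=\cC^+(y)-y\,\cC^-(y)$, with $\cC^\pm(y)\ge0$ for $y\ge0$. The map $\cC^+$
is a continuous quadratic polynomial on $L^\infty(K)$, and $\cC^-$ is affine and
continuous on both $L^1(K)$ and $L^\infty(K)$. In particular, for
$0\le y\in L^1(K)$ the quotient $\cC(y)/(y+\half)$ is defined in
$(-\infty,\infty]$ and has an integrable negative part.

We will approximate \eqref{eq}, for $\delta\in(0,1)$, by the damped problem
\begin{equation}\label{approx}
 \cT n^\delta=\eps^{-2}\cC(n^\delta)-\delta(n^\delta)^3,\qquad
 n^\delta(0)=\min\{\max\{\nin,\delta\},\delta^{-1}\},
\end{equation}
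which has a unique global bounded solution (Subsection~\ref{sub:reg}).

\begin{definition}\label{def:weak}
A measurable function $n\ge0$ on $[0,\infty)\times\Omega$ with $n(0)=\nin$ is a
\emph{weak solution} to \eqref{eq} if the following holds for every $t>0$. The
energy defect satisfies
\[
 \cD(t):=E-\io\omega\,n(t)\ge0,
\]
the function $\cC(n)/(n+\half)$ belongs to $L^1((0,t)\times\Omega)$, and
\begin{equation}\label{login}
 \io\theta\,\ell(n)\Big|_0^t\ \ge\ \int_0^t\!\!\io
 \Big(\ell(n)\,\cT\theta+\frac{\theta\,\cC(n)}{\eps^2(n+\half)}\Big)\de t'
 -\frac{C_*}{\eps^2}\int_0^t\|\theta\|_\infty\,\cD\de t'
\end{equation}
for all $0\le\theta\in X_t$, where $C_*:=6\Lambda_*/\omega_*$. The solution is
called \emph{suitable} if, along some sequence $\delta\searrow0$, one has
$\ell(n^\delta(t))\rightharpoonup\ell(n(t))$ in $L^2(\Omega)$ for every $t\ge0$.
A \emph{strong solution} on $[0,\tau]$ is a nonnegative function in $X_\tau$
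which satisfies \eqref{eq:1} almost everywhere.
\end{definition}

\begin{remark}
If $\cD=0$, then \eqref{login} says that $n$ solves the renormalized equation up
to a nonnegative measure, while conserving energy. Strong solutions satisfy
\eqref{login} with equality and with $\cD=0$. For bounded data a strong solution
exists locally by Picard iteration, and it can be continued as long as it stays
bounded.
\end{remark}

\begin{theorem}[Global existence of weak solutions]\label{thm:global}
Under Hypothesis~\ref{hyp:1}, problem \eqref{eq} has a suitable weak solution.
\end{theorem}

We compare a solution with a profile $g$ by means of the relative energies
\[
 \cR_\sigma(n|g)(t):=\cD(t)+\io\omega\,r_\sigma\big(n(t)\,|\,g(t)\big),
 \qquad\sigma\in\{\ell,s\}.
\]

\begin{theorem}[Weak-strong uniqueness]\label{thm:ws}
Under Hypothesis~\ref{hyp:1}, let $n$ be any weak solution and let $g$ be a strong
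solution on $[0,\tau]$. Then, for all $t\in[0,\tau]$,
\[
 \cR_\ell(n|g)(t)\le\cR_\ell(n|g)(0)\,
 \exp\Big(\frac{C_*}{\eps^2}\int_0^t\|\omega(g+\half)\|_\infty\de t'\Big).
\]
In particular, if $g(0)=\nin$, then $n=g$ and $\cD=0$ on $[0,\tau]$.
\end{theorem}

\subsection{Fourier's law}

Thermalization requires sufficiently many collisions. To express this, we
introduce the positive operator $\cP\phi(k)=\int\phi(k')\,\cP(k,\mathrm dk')$
defined by
\[
 \int_K\psi\,\cP\phi\de k=\sum_{i\ne j}\int\psi_i\,\phi_j\de\Lambda .
\]

\begin{hypothesis}\label{hyp:2}
The crystal has the following properties.
\begin{itemize}
\item[(a)] The function $\cP1$ is bounded below by a positive constant.
\item[(b)] The operator $\cP^2$ has a kernel $\varpi(k,l)$ with respect to
$\mathrm dl$, and the family $\{\varpi(k,\cdot)\}_{k\in K}$ is uniformly
integrable.
\item[(c)] If $\phi\in L^\infty(K)$ and $\phi_0=\phi_1+\phi_2$ holds
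$\Lambda$-a.e., then $\phi$ is a multiple of $\omega$.
\item[(d)] The preimage under $v$ of any affine hyperplane is a null set.
\end{itemize}
\end{hypothesis}

We fix a positive function $\Tin\in C^\infty(\TT^d)$, with no restriction on its
size or oscillation. As shown below, there is $\gamma_0>0$ such that, for
$\gamma\in[0,\gamma_0]$, problem \eqref{heat}--\eqref{kappa} is well defined and
has a global smooth solution $T$. We measure the preparation of the datum by
\[
 \rho:=\big\|\sqrt{\nin}-\sqrt{M_{\Tin}}\big\|,\qquad\text{so that}\qquad
 \rho^2\le\|\nin-M_{\Tin}\|_{L^1(\Omega)} .
\]
From now on, $\gamma_0$, $\eps_0$, $\eta_0$, $c$ and $C$ denote positive constants
which depend only on $\omega$, $\Lambda$ and $\Tin$.

\begin{theorem}[Fourier's law for the pure crystal]\label{thm:pure}
Assume Hypotheses~\ref{hyp:1} and~\ref{hyp:2}, with $\gamma=0$ and $d\le3$. There
exist $\eta_0$ and $C$ with the following property. If
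\begin{equation}\label{prep}
 \eps+\|\nin-M_{\Tin}\|_\infty+\eps^{-d/2}\rho\le\eta_0 ,
\end{equation}
then \eqref{eq} has a global bounded strong solution $n$, which is also its only
weak solution, and
\begin{align}
 \sup_{t\ge0}\Big(\big\|\sqrt{n(t)}-\sqrt{M_{T(t)}}\big\|^2+\cD(t)\Big)
 &\le C(\eps^2+\rho^2),\label{estA}\\
 \int_0^\tau\big\|J(n)+\kappa(T)\nabla T\big\|_{L^1(\TT^d)}\de t
 &\le C(1+\tau)\Big(\eps^2+\rho+\frac{\rho^2}\eps\Big)
 \quad\text{for all }\tau>0.\label{estB}
\end{align}
This applies in particular to $\nin=M_{\Tin}$ for all small $\eps$.
\end{theorem}

\begin{theorem}[Fourier's law for data of finite energy]\label{thm:rough}
Assume Hypotheses~\ref{hyp:1} and~\ref{hyp:2}, in any dimension. There exist
$\eps_0$ and $C$ such that, for $0<\gamma\le\gamma_0$ and $\eps\le\eps_0$, every
suitable weak solution satisfies \eqref{estA} and \eqref{estB} with the constant
$e^{C/\gamma}$ in place of $C$. No condition such as \eqref{prep} is required.
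\end{theorem}

\begin{corollary}[Vanishing disorder]\label{cor}
In Theorem~\ref{thm:rough}, let $\eps\to0$, $\nin_\eps\to M_{\Tin}$ in
$L^1(\Omega)$ and $\gamma_\eps\to0$, with
$\gamma_\eps|\ln(\eps+\rho_\eps)|\to\infty$. Then $n_\eps\to M_T$ in
$L^\infty(0,\infty;L^1(\Omega))$, where $T$ solves \eqref{heat} with the
conductivity of the pure crystal.
\end{corollary}

\begin{remark}
For $\gamma=0$, a distribution carried by modes which can neither split nor merge
with each other transports entropy without producing any. Such states are excluded
by the $L^\infty$ bound in Theorem~\ref{thm:pure}, and they are damped by the
elastic term in Theorem~\ref{thm:rough}.
\end{remark}

Our last statement provides a model with exact conservation of the wave vector.
It is a three-component variant of the lattice in \cite[(3.11)]{SpohnMicro}, in
which the on-site anharmonic potential is the product of the three displacements.

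\begin{proposition}[An admissible crystal]\label{prop:ex}
Let $d=B=3$, let $w_j\in\{1,2,3\}$ be congruent to $j$ modulo $3$, and set
\[
 \omega(a,p):=1+\sum_{i=1}^3w_{a+i}\,(1-\cos p^i).
\]
Let $|\Psi|^2=(\omega_0\omega_1\omega_2)^{-1}$ if the three branches are distinct,
and $\Psi=0$ otherwise. Then $\omega$ and $\Lambda$ satisfy
Hypotheses~\ref{hyp:1} and~\ref{hyp:2}.
\end{proposition}

\section{Preliminaries}\label{sec:pre}

We use a common notation for the two kinds of collision. Let
$\mathrm d\Sigma:=\half\,\Pi(k_0,\mathrm dk_1)\de k_0$, which is a symmetric
measure on pairs with $\omega_0=\omega_1$. Let $\Xi:=\Lambda+\gamma\Sigma$, a
measure on the disjoint union of $K^3$ and $K^2$. It is reflection invariant and
has bounded marginals. We put
\begin{align*}
 [\phi]&:=\phi_0-\phi_1-\phi_2, & R(y)&:=y_1y_2-y_0(1+y_1+y_2)
 &&\text{on triads},\\
 [\phi]&:=\phi_0-\phi_1, & R(y)&:=y_1-y_0 &&\text{on pairs}.
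\end{align*}
Then
\begin{equation}\label{weakC}
 \int_K\phi\,\cC(y)\de k=\int R(y)[\phi]\de\Xi,\qquad [\omega]=0 .
\end{equation}

\begin{lemma}[Convexity]\label{lem:convex}
Let $0\le\theta\in L^\infty(\Omega)$. For $0\le n\in L^1(\Omega)$ set
$Y:=n+\half$ and
\[
 \cJ_\theta(n):=\io\frac{\theta\,\cC(n)}Y+C_*\|\theta\|_\infty\io\omega Y .
\]
Then $\cJ_\theta(n)+\gamma\io\theta$ is a sum of integrals of nonnegative convex
functions of the values of $\ell(n)$. In particular, $\cJ_\theta$ is lower
semicontinuous with respect to weak convergence of $\ell(n)$ in $L^2(\Omega)$.
\end{lemma}

\begin{proof}
On triads we have $R(n)=Y_1Y_2-Y_0Y_1-Y_0Y_2+\frac14$. Therefore
\[
 \frac R{Y_0}+Y_1+Y_2=\frac{Y_1Y_2}{Y_0}+\frac1{4Y_0},\qquad
 -\frac R{Y_1}+Y_1+Y_2=Y_0+\frac{Y_0Y_2}{Y_1}+\sinh(\ln2Y_1),
\]
and likewise with the indices $1$ and $2$ exchanged. Since $2Y_i\ge1$, these three
expressions are nonnegative and convex in $(\ln Y_0,\ln Y_1,\ln Y_2)$. On pairs,
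\[
 R(n)[\theta/Y]+\theta_0+\theta_1=\theta_0Y_1/Y_0+\theta_1Y_0/Y_1
\]
has the same properties, and
$\int(\theta_0+\theta_1)\de\Sigma=\int_K\theta\de k$. What remains of
$\cJ_\theta(n)+\gamma\io\theta$ is
\[
 C_*\|\theta\|_\infty\io\omega Y
 -\iint(\theta_0+\theta_1+\theta_2)(Y_1+Y_2)\de\Lambda\de x .
\]
By the choice of $C_*$, this is the integral of $Y=e^{\ell(n)}$ against a
nonnegative weight. Semicontinuity follows from the lemmas of Mazur and Fatou.
\end{proof}

The entropy produced by a single collision is $D(y):=R(y)[s'(y)]$. Since
$e^{-s'(y)}=y/(1+y)$, for both kinds of collision we have
\begin{equation}\label{Rexp}
 R(y)=\prod_i(1+y_i)\,\Big(e^{-\sum_{i\ge1}s'(y_i)}-e^{-s'(y_0)}\Big),
\end{equation}
and hence $D\ge0$.

\begin{lemma}[Entropy production]\label{lem:D}
Let $y_i>0$ and $\beta:=\max_is'(y_i)$. Then
\begin{equation}\label{Rbeta}
 |R(y)|\,\beta\le4D(y)+C\Big(D(y)\big(1+\textstyle\sum_iy_i\big)\Big)^{1/2}.
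\end{equation}
On pairs, moreover,
\begin{equation}\label{Dpair}
 D(y)\ge|s(y_0)-s(y_1)|^2 .
\end{equation}
\end{lemma}

\begin{proof}
If $|[s'(y)]|\ge\beta/4$, then $|R|\beta\le4D$. Otherwise both $s'(y_0)$ and
$\sum_{i\ge1}s'(y_i)$ are at least $3\beta/4$, because one of them is at least
$\beta$. Thus $s'(y_i)\ge\beta/3$ for two indices $i$. As $y\le1/s'(y)$, formula
\eqref{Rexp} and the mean value theorem give
\[
 |R|\le(1+3/\beta)^2\big(1+\textstyle\sum_iy_i\big)e^{-3\beta/4}\,|[s'(y)]| .
\]
Multiplying by $|R|\beta^2$ proves \eqref{Rbeta}. Next, the inequality
$\ln z\le\sqrt z-1/\sqrt z$ for $z=1+1/y$ reads
\begin{equation}\label{sprime}
 s'(y)^2\le\frac1{y(1+y)}=-s''(y).
\end{equation}
Estimate \eqref{Dpair} follows by applying the Cauchy--Schwarz inequality to
$\int_{y_0}^{y_1}s'$.
\end{proof}

\begin{lemma}\label{lem:r}
Let $I\subset(0,\infty)$ be a compact interval. Uniformly for $g\in I$ and $y\ge0$,
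the quantities $r_\ell(y|g)$, $r_s(y|g)$ and $(\sqrt y-\sqrt g)^2$ are comparable.
Moreover,
\[
 |s(y)-s(g)|^2\le C_I\,r_s(y|g),\qquad y\le C_I\,(1+r_s(y|g)).
\]
\end{lemma}

\begin{proof}
Each of the three functions is continuous, vanishes only at $y=g$, has a positive
second derivative there, and is asymptotic to $y$ at infinity. This proves the
first claim and the last bound. By \eqref{sprime}, we also have
$|s(y)-s(g)|\le2|\sqrt y-\sqrt g|$.
\end{proof}

We turn to the linearized operator. Write
$\cC(M_T+h)=-\cL_Th+\cB(h,h)$, with $\cB$ symmetric and bilinear. Both $\cL_T$ and
$\cB$ commute with the reflection and take values in
\[
 Z:=\Big\{h\in L^\infty(K):\ \int_K\omega h\de k=0\Big\},
\]
a space which contains all bounded odd functions. Set $M=M_T$, $W:=M(1+M)$ and
$\Gamma:=M_0\prod_{i\ge1}(1+M_i)$. Linearizing \eqref{Rexp}, we find
\begin{equation}\label{form}
 \int_K\phi\,\cL_Th\de k=\int\Gamma\,[h/W]\,[\phi]\de\Xi .
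\end{equation}
Let $T_-:=\min\Tin$ and $T_+:=\max\Tin$. For $\gamma=0$ and $T\in[T_-,T_+]$, we
separate the diagonal terms in \eqref{form} and use Hypothesis~\ref{hyp:2}(a) to
obtain
\begin{equation}\label{split}
 \cL_Th=\nu_Th-\cK_Th,\qquad \nu_T(k)\ge\nu_*>0,\qquad|\cK_Th|\le C\,\cP|h| .
\end{equation}

\begin{lemma}[Linearized operator]\label{lem:L}
Assume Hypothesis~\ref{hyp:2}. There is $\gamma_0\in(0,1]$ such that, for
$\gamma\in[0,\gamma_0]$ and $T\in[T_-,T_+]$,
\begin{equation}\label{decay}
 \|e^{-t\cL_T}\|_{Z\to Z}\le Ce^{-ct}\quad\text{for all }t\ge0 .
\end{equation}
Hence $\cL_T$ is invertible on $Z$. The matrix $\kappa$ is symmetric, positive
definite and smooth in $(T,\gamma)$. Finally,
\begin{equation}\label{gap}
 \int[\phi]^2\de\Lambda\ge c\,\|\phi-\bar\phi\|_K^2
 \quad\text{for all }\phi\in L^\infty(K).
\end{equation}
\end{lemma}

\begin{proof}
Let first $\gamma=0$. For $\operatorname{Re}z\ge0$ set $A:=(\nu_T+z)^{-1}\cK_T$.
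By \eqref{split} and Hypothesis~\ref{hyp:2}(b), $A^2$ has a kernel with uniformly
integrable rows, so it is the adjoint of a weakly compact operator on $L^1(K)$.
The product of two weakly compact operators on $L^1$ is compact
\cite[Sec.~VI.8]{DS}. Hence $A^4$ is compact, and $\cL_T+z=(\nu_T+z)(1-A)$ is a
Fredholm operator of index zero on $L^\infty(K)$. The same is true on $Z$, since
$L^\infty(K)=Z\oplus\mathbb C\,W\omega$ is an invariant splitting.

Suppose that $(\cL_T+z)h=0$ with $h\in Z$. By \eqref{form},
\[
 \int\Gamma\,|[h/W]|^2\de\Lambda+z\int_K\frac{|h|^2}W\de k=0 .
\]
If $z\ne0$, this forces $h=0$. If $z=0$, Hypothesis~\ref{hyp:2}(c) gives
$h\in\mathbb C\,W\omega$, and again $h=0$. The spectrum of the bounded operator
$\cL_T|_Z$ therefore lies in the open right half-plane, which yields
\eqref{decay}. Such a bound survives small bounded perturbations. By compactness
it holds uniformly for $T\in[T_-,T_+]$ and small $\gamma$.

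The operator $\cL_T$ is smooth in $(T,\gamma)$, and so is its inverse. Let
$h^j:=\cL_T^{-1}(v_j\partial_TM)$. Since $\partial_TM=W\omega/T^2$, we have
$\kappa_{ij}=T^2\int\Gamma[h^i/W][h^j/W]\de\Xi$. A null vector $\zeta$ of this
matrix satisfies $\sum_j\zeta_j\cL_Th^j=0$, that is, $\zeta\cdot v=0$. Thus
$\zeta=0$ by Hypothesis~\ref{hyp:2}(d).

For \eqref{gap}, take $\gamma=0$ and $L\psi:=\cL_T(W\psi)$. The operator
$S\psi:=\half L^{-1}(\psi-\bar\psi)$, with the inverse taken among odd functions,
is symmetric and bounded on $L^\infty$. By duality and interpolation it is bounded
on $L^2$. For odd $\psi$, the Cauchy--Schwarz inequality for the form of $L$ gives
\[
 \|\psi\|_K^4=(LS\psi,\psi)^2\le(\psi,S\psi)(L\psi,\psi)
 \le C\|\psi\|_K^2\int[\psi]^2\de\Lambda .
\]
We take $\psi=\phi-\bar\phi$ and use the reflection invariance of $\Lambda$.
\end{proof}

\section{Global existence of weak solutions}\label{sec:global}

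\subsection{Proof of Theorem~\ref{thm:global}: regularized equation}\label{sub:reg}

Since $\|\cC(y)\|_\infty\le C(1+\|y\|_\infty^2)$, we can choose $N\ge\delta^{-1}$
such that $\eps^{-2}\|\cC(y)\|_\infty\le\delta N^3$ whenever $0\le y\le N$. On the
right-hand side of \eqref{approx}, replace $n^\delta$ by its truncation to $[0,N]$.
The resulting map is globally Lipschitz on $L^\infty(\Omega)$, so Picard iteration
along characteristics gives a global solution. The right-hand side is nonpositive
where $n^\delta\ge N$ and nonnegative where $n^\delta\le0$. Thus
$0\le n^\delta\le N$, and the truncation is inactive. Moreover,
$\cT n^\delta\ge-C_{\delta,\eps}n^\delta$, so that $n^\delta$ is bounded away from
zero on bounded time intervals.

\subsection{Proof of Theorem~\ref{thm:global}: a priori estimates}

Testing \eqref{approx} by $\omega$ gives
\begin{equation}\label{energy}
 \io\omega n^\delta(t)+\delta\int_0^t\!\!\io\omega(n^\delta)^3\de t'
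 =E^\delta:=\io\omega n^\delta(0),
\end{equation}
and $E^\delta\to E$ as $\delta\searrow0$. Hence $\ell(n^\delta)$ is bounded in
$L^\infty(0,\infty;L^2(\Omega))$. By H\"older's inequality,
\begin{equation}\label{sink}
 \delta\int_0^t\|n^\delta\|^2\de t'
 \le(\delta t)^{1/3}(E^\delta/\omega_*)^{2/3}\longrightarrow0 .
\end{equation}
The chain rule yields
\begin{equation}\label{logdelta}
 \cT\ell(n^\delta)\ge\frac{\cC(n^\delta)}{\eps^2(n^\delta+\half)}
 -\delta(n^\delta)^2\ge-\eps^{-2}\cC^-(n^\delta)-\delta(n^\delta)^2 .
\end{equation}
So the negative part of $\cT\ell(n^\delta)$ is bounded in $L^1((0,t)\times\Omega)$,
uniformly in $\delta$. Its integral equals $\io\ell(n^\delta)\big|_0^t$ and is also
bounded. Consequently $\cT\ell(n^\delta)$ is bounded in $L^1((0,t)\times\Omega)$.

\subsection{Proof of Theorem~\ref{thm:global}: passage to the limit}

For $\psi\in C(\Omega)$, the functions
$t\mapsto\io\ell(n^\delta(t,x+tv/\eps,k))\,\psi(x,k)$ have locally bounded
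variation, uniformly in $\delta$. We apply Helly's theorem to a countable dense set
of such $\psi$ and use the $L^2$ bound. This gives a sequence along which
$\ell(n^\delta(t))$ converges weakly in $L^2(\Omega)$ for every $t\ge0$. The limit
is measurable and not smaller than $-\ln2$, so it has the form $\ell(n(t))$ with
$n\ge0$. Clearly $n(0)=\nin$. By convexity of the exponential,
\begin{equation}\label{lsc}
 \io\psi\,n(t)\le\liminf_{\delta\searrow0}\io\psi\,n^\delta(t)
 \quad\text{for all }0\le\psi\in L^\infty(\Omega).
\end{equation}
In particular $\cD\ge0$.

Let $0\le\theta\in X_t$. From \eqref{energy}--\eqref{logdelta} we get
\[
 \io\theta\,\ell(n^\delta)\Big|_0^t\ge\int_0^t\!\!\io\ell(n^\delta)\,\cT\theta\de t'
 +\frac1{\eps^2}\int_0^t\Big(\cJ_\theta(n^\delta)
 -C_*\|\theta\|_\infty\Big(E+\frac12\io\omega\Big)\Big)\de t'-o(1).
\]
The terms which are linear in $\ell(n^\delta)$ converge. By Lemma~\ref{lem:convex}
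and Fatou's lemma, the inequality persists with $n$ in place of $n^\delta$, and it
is then exactly \eqref{login}. The choice $\theta=1$ shows that
$\cC(n)/(n+\half)$ is integrable. \qed

\section{Relative energy inequality and weak-strong uniqueness}\label{sec:ws}

\begin{proof}[Proof of Theorem~\ref{thm:ws}]
Set $\theta:=\omega(g+\half)\in X_\tau$ and $z:=\ell(n)-\ell(g)$. Then
\begin{equation}\label{affine}
 \cR_\ell(n|g)=E-\io\omega g-\io\theta\,\big(\ell(n)-\ell(g)\big).
\end{equation}
We have $\cT\theta=\eps^{-2}\omega\,\cC(g)$ and
$\cT(\theta\ell(g)-\omega g)=\ell(g)\,\cT\theta$. Hence \eqref{login} gives
\begin{equation}\label{relen}
 \eps^2\,\cR_\ell(n|g)\Big|_0^t
 \le-\int_0^t\!\!\io\Big(\frac{\theta\,\cC(n)}{n+\half}+\omega z\,\cC(g)\Big)\de t'
 +C_*\int_0^t\|\theta\|_\infty\cD\de t' .
\end{equation}
By \eqref{weakC}, the contribution of one collision to the first integrand is
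\[
 R(n)[\omega e^{-z}]=R(n)[\omega(e^{-z}-1)].
\]
As a function of $z$, this vanishes at $z=0$, where its differential is
$-R(g)[\omega z]$. We now bound each convex integrand in Lemma~\ref{lem:convex}
from below by its tangent at $\ell(g)$, and obtain
\[
 \cJ_\theta(n)\ge-\io\omega z\,\cC(g)+C_*\|\theta\|_\infty\io\theta\,(1+z).
\]
Equivalently,
\[
 \io\Big(\frac{\theta\,\cC(n)}{n+\half}+\omega z\,\cC(g)\Big)
 \ge-C_*\|\theta\|_\infty\io\omega\,r_\ell(n|g).
\]
The right-hand side of \eqref{relen} is therefore at most
$C_*\int_0^t\|\theta\|_\infty\cR_\ell(n|g)\de t'$. Since $\cR_\ell(n|g)$ is bounded
on $[0,\tau]$, Gr\"onwall's lemma applies.
\end{proof}

\section{The diffusive limit}\label{sec:limit}

In this section Hypothesis~\ref{hyp:2} holds and $\gamma\in[0,\gamma_0]$. The
exponent in Theorem~\ref{thm:ws} is of order $\eps^{-2}$. We shall reduce it to
order one by working with $\cR_s$ and with a profile $g$ close to a local
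equilibrium.

\subsection{Construction of an approximate solution}\label{sub:hilbert}

In the variable $w=e(T)$, equation \eqref{heat} reads
$\partial_tw=\dive(A_\gamma(w)\nabla w)$. By Lemma~\ref{lem:L}, $A_\gamma$ is
smooth and elliptic on $[e(T_-),e(T_+)]$, uniformly in $\gamma$. We use the
classical theory of such equations \cite[Ch.~III--V]{LSU}: there is a unique global
smooth solution, it stays in the range of its datum, and its derivatives of each
order are bounded uniformly in time, in terms of the datum, the ellipticity
constant and the derivatives of $A_\gamma$. By the energy estimate and Poincar\'e's
inequality, $w$ converges exponentially in $L^2$ to its mean. By interpolation,
every derivative of $T$ of positive order is $O(e^{-ct})$, uniformly in $x$ and
$\gamma$.

With $M=M_{T(t,x)}$ and $\cL=\cL_{T(t,x)}$, we define
\begin{align*}
 g^{(1)}&:=-\cL^{-1}(v\cdot\nabla M),\\
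 g^{(2)}&:=\cL^{-1}\big(\cB(g^{(1)},g^{(1)})-\partial_tM-v\cdot\nabla g^{(1)}\big),\\
 g^{(3)}&:=\cL^{-1}\big(2\cB(g^{(1)},g^{(2)})-\partial_tg^{(1)}
 -v\cdot\nabla g^{(2)}\big).
\end{align*}
In the first and third lines the argument of $\cL^{-1}$ is odd, and so lies in $Z$.
In the second line it is even. It lies in $Z$ by \eqref{heat}, since
$\int_K\omega v\,g^{(1)}\de k=-\kappa(T)\nabla T$. These three functions and their
first derivatives in $(t,x)$ are $O(e^{-ct})$ in $L^\infty(\Omega)$. We add the odd
initial layer
\[
 g^*(t,x):=-\exp\big(-\eps^{-2}t\,\cL_{\Tin(x)}\big)\,g^{(1)}(0,x).
\]
By \eqref{decay} and Duhamel's formula, $g^*$ and $\nabla g^*$ are
$O(e^{-ct/\eps^2})$. Finally, we set
\[
 g:=M+h+h',\qquad h:=\eps(g^{(1)}+g^*),\qquad h':=\eps^2g^{(2)}+\eps^3g^{(3)} .
\]
Then $h$ is odd, and
\begin{equation}\label{gprop}
 \|h\|_\infty^2+\|h'\|_\infty\le C\eps^2e^{-ct},\qquad
 \|g(0)-M_{\Tin}\|_\infty\le C\eps^2 .
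\end{equation}

Consider the residual $\cA(g):=\cT g-\eps^{-2}\cC(g)$. Among the terms which do not
contain $g^*$, those of order $\eps^{-1}$, $1$ and $\eps$ cancel by construction.
The terms which contain $g^*$ add up to
\[
 \eps^{-1}(\cL_T-\cL_{\Tin})g^*+v\cdot\nabla g^*
 -\cB\big(2g^{(1)}+2\eps^{-1}h'+g^*,g^*\big),
\]
and $\cL_T-\cL_{\Tin}=O(t)$. Since the even functions $M$ and $g^{(2)}$ carry no
flux, we conclude, after decreasing $c$, that
\begin{equation}\label{resid}
 \|\cA(g)\|_\infty+\|J(g)+\kappa(T)\nabla T\|_\infty
 \le C\big(\eps^2e^{-ct}+e^{-ct/\eps^2}\big).
\end{equation}

\subsection{The relative entropy production}

In this subsection all functions depend on $k$ only. For positive $y$ and $g$, we
write
\[
 u:=s(y)-s(g),\qquad\theta:=\frac\omega{s'(g)},\qquad b:=\Big(\frac1{s'}\Big)',
\]
and we define
\[
 \cF(y|g):=\int_K\big(\theta\,s'(y)\,\cC(y)+\omega\,b(g)\,u\,\cC(g)\big)\de k .
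\]

\begin{proposition}\label{prop:key}
There are constants $\alpha_0,\eta>0$ with the following property. Let
$T\in[T_-,T_+]$ and $g=M_T+h+h'$, where $h$ is odd and
$\alpha:=\|h\|_\infty+\|h'\|_\infty\le\alpha_0$. Let $y\in L^\infty(K)$ be bounded
away from zero. Suppose that one of the following holds:
\begin{itemize}
\item[(i)] $\gamma>0$, in which case we set $\mu:=\gamma$;
\item[(ii)] $\gamma=0$ and $\|u\|_\infty\le\eta/2$, in which case we set $\mu:=1$.
\end{itemize}
Then, with constants independent of $y$,
\begin{equation}\label{key}
 \cF(y|g)\ge c\mu\,\|u-\bar u\|_K^2
 -C\big(\mu^{-1}\|h\|_\infty^2+\|h'\|_\infty\big)\int_Kr_s(y|g)\de k .
\end{equation}
\end{proposition}

\begin{proof}
Write $M=M_T$. Fix a compact interval $I\subset(0,\infty)$ whose interior contains
all values of $M_T$ for $T\in[T_-,T_+]$. We take $\alpha_0$ so small that $g$ has
values in $I$, and we set $\eta:=\frac13\min_Is$. On a given collision, we regard
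$y,g,M,h,u$ as vectors with two or three components, and we put
$r:=\sum_ir_s(y_i|g_i)$. By Lemma~\ref{lem:r},
\begin{equation}\label{ur}
 |u|^2\le Cr,\qquad\text{and}\qquad
 1+\textstyle\sum_iy_i\le Cr\ \text{ if }|u|\ge\eta .
\end{equation}
By \eqref{weakC}, we have $\cF=\int F\de\Xi$ with
$F:=R(y)[\theta s'(y)]+R(g)[\omega b(g)u]$.

\smallskip
\emph{Step 1: splitting.} Let $\chi(u)\in[0,1]$ be smooth, equal to $1$ for
$|u|\le\eta$ and to $0$ for $|u|\ge2\eta$. On its support, $y=s^{-1}(s(g)+u)$ is a
smooth function of $(u,g)$. Thus
\[
 G(u,g):=\chi(u)\,R(y)\Big[\frac{\omega s'(y)}{s'(g)}\Big]+R(g)[\omega b(g)u]
\]
is a smooth function of the independent variables $u_i\in\R$ and $g_i\in I$, and
\[
 F=G(u,g)+(1-\chi(u))\,R(y)[\theta s'(y)].
\]
At $u=0$, the quotient $s'(y_i)/s'(g_i)$ equals $1$ and has derivative $-b(g_i)$
with respect to $u_i$. Together with $[\omega]=0$, this shows that $G$ and
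$\nabla_uG$ vanish at $u=0$ for \emph{every} $g$. Moreover, $G$ is linear in $u$
for $|u|\ge2\eta$, so that $\nabla_u^2G$ and its derivatives in $g$ are bounded.
It follows that, for all $u$,
\begin{equation}\label{Gder}
 |\nabla_gG|+|\nabla_g^2G|\le C|u|^2,\qquad|\nabla_u\nabla_gG|\le C|u| .
\end{equation}

\emph{Step 2: expansion around $M$.} Since $s'(M)=\omega/T$, we have
$|\theta-T|\le C\alpha$. If $\alpha_0$ is small and $|u|\ge\eta$, then
\eqref{Rbeta}, Young's inequality and \eqref{ur} give
\[
 R(y)[\theta s'(y)]\ge TD(y)-C\alpha|R(y)|\beta\ge\tfrac T2D(y)-C\alpha^2r .
\]
We expand $G$ in $g$ at fixed $u$, using \eqref{Gder} and \eqref{ur}. This yields
\begin{equation}\label{expand}
 F\ge F^+ +h\cdot\nabla_gG(u,M)-C\big(\alpha^2+\|h'\|_\infty\big)r,
\end{equation}
where $F^+:=G(u,M)+\frac T2(1-\chi)D(y)$. As $R(M)=0$, we have
$G(u,M)=\chi\,TD(\tilde y)$ with $\tilde y:=s^{-1}(s(M)+u)$. In particular
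$F^+\ge0$.

\smallskip
\emph{Step 3: the term of first order.} The reflection preserves $\Xi$, $\omega$
and $M$, and changes the sign of $h$. Hence
\[
 \int h\cdot\nabla_gG(u,M)\de\Xi
 =\frac12\int h\cdot\big(\nabla_gG(u,M)-\nabla_gG(\bar u,M)\big)\de\Xi .
\]
By \eqref{Gder}, the last integrand is bounded by
$C\|h\|_\infty(|u|+|\bar u|)|u-\bar u|$. Since $\Xi$ has bounded marginals,
\begin{equation}\label{parity}
 \Big|\int h\cdot\nabla_gG(u,M)\de\Xi\Big|
 \le C\|h\|_\infty\|u\|_K\|u-\bar u\|_K .
\end{equation}

\emph{Step 4: dissipation of the odd part.} We claim that
\begin{equation}\label{odd}
 \int F^+\de\Xi\ge c\mu\|u-\bar u\|_K^2-C\alpha^2\|u\|_K^2 .
\end{equation}
In case (i) we discard the triads. On pairs $M_0=M_1$, so \eqref{Dpair} gives
\[
 D(\tilde y)\ge|u_0-u_1|^2\ \text{ where }\chi>0,\qquad
 D(y)\ge\half|u_0-u_1|^2-C\alpha^2 .
\]
Since $1-\chi\le\eta^{-2}|u|^2$, we find
$F^+\ge\frac T4|u_0-u_1|^2-C\alpha^2|u|^2$. Furthermore, $\Pi u$ is even, whence
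\[
 \int|u_0-u_1|^2\de\Sigma=\|u-\Pi u\|_K^2\ge\tfrac14\|u-\bar u\|_K^2 .
\]
This proves \eqref{odd}. In case (ii) we have $\chi=1$, and $\tilde y$ takes values
in a fixed compact subset of $(0,\infty)$. By \eqref{Rexp}, $F^+\ge c[\phi]^2$ with
$\phi:=s'(\tilde y)$. As $M$ is even, $|\phi-\bar\phi|\ge c|u-\bar u|$, and
\eqref{odd} follows from \eqref{gap}.

To obtain \eqref{key}, we integrate \eqref{expand}, insert \eqref{parity} and
\eqref{odd}, and use Young's inequality and Lemma~\ref{lem:r}.
\end{proof}

\subsection{A relative energy inequality uniform in $\eps$}

Let $g$ be the profile of Subsection~\ref{sub:hilbert}, with $\eps\le\eps_0$ so
small that $\alpha\le\alpha_0$ at every $(t,x)$. We treat two situations at once.
In case (i), $\gamma>0$ and $n$ stands for $n^\delta$, with the defect computed
from $E^\delta$. In case (ii), $\gamma=\delta=0$ and $n$ is a strong solution such
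that $u=s(n)-s(g)$ satisfies $|u|\le\eta/2$. The symbol $o(1)$ denotes terms which
vanish as $\delta\searrow0$, for fixed $\eps$ and $\gamma$ and locally uniformly in
time. They are absent in case (ii).

By the chain rule,
\[
 \cT\big(\omega r_s(n|g)-\omega n\big)=-\theta s'(n)\,\cT n-\omega b(g)u\,\cT g .
\]
Writing $\cR:=\cR_s(n|g)$, we deduce
\[
 \frac{\mathrm d\cR}{\mathrm dt}+\frac1{\eps^2}\int_{\TT^d}\cF(n|g)\de x
 =-\io\omega b(g)u\,\cA(g)+\delta\io\theta s'(n)n^3 .
\]
We have $ns'(n)\le1$ and $\|u\|\le C\sqrt\cR\le C\eps^{-2}(\cR+\eps^4)$. Therefore
\eqref{gprop}, \eqref{resid} and \eqref{key} imply
\[
 \frac{\mathrm d\cR}{\mathrm dt}+\frac{c\mu}{\eps^2}\|u-\bar u\|^2
 \le C\Big(\frac{e^{-ct}}\mu+\frac{e^{-ct/\eps^2}}{\eps^2}\Big)(\cR+\eps^4)
 +C\delta\|n\|^2 .
\]
The coefficient of $\cR+\eps^4$ has integral at most $C/\mu$ over $(0,\infty)$. By
Lemma~\ref{lem:r} and \eqref{gprop}, $\cR(0)\le C(\rho^2+\eps^4)+o(1)$. Gr\"onwall's
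lemma and \eqref{sink} now give
\begin{equation}\label{unif}
 \cR(t)+\frac1{\eps^2}\int_0^t\|u-\bar u\|^2\de t'
 \le e^{C/\mu}(\rho^2+\eps^4)+o(1).
\end{equation}

To estimate the flux, we note that $\omega(n-g)=\theta u+\omega r_s(n|g)$, that
$|\theta-T|\le C\eps$, and that $\int_Kvu\de k=\half\int_Kv(u-\bar u)\de k$. Hence
\[
 \|J(n)-J(g)\|_{L^1(\TT^d)}
 \le C\big(\eps^{-1}\|u-\bar u\|+\sqrt\cR+\eps^{-1}\cR\big).
\]
Together with \eqref{resid} and \eqref{unif}, this shows that
\begin{equation}\label{flux}
 \int_0^\tau\|J(n)+\kappa(T)\nabla T\|_{L^1(\TT^d)}\de t
 \le e^{C/\mu}(1+\tau)\Big(\eps^2+\rho+\frac{\rho^2}\eps\Big)+o(1).
\end{equation}

\subsection{Proof of Theorem~\ref{thm:rough} and of Corollary~\ref{cor}}

Let $n$ be a suitable weak solution. By \eqref{affine}, we have
$\cR_\ell(n^\delta|g)(t)\to\cR_\ell(n|g)(t)$ for every $t$. Lemma~\ref{lem:r} and
\eqref{unif} thus give
\[
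 \cD(t)+\big\|\sqrt{n(t)}-\sqrt{g(t)}\big\|^2
 \le C\,\cR_\ell(n|g)(t)\le e^{C/\gamma}(\rho^2+\eps^4).
\]
Since $|g-M_T|\le C\eps$, this proves \eqref{estA}.

Next, let $\zeta(x)$ be a measurable vector field with $|\zeta|\le1$. We apply
\eqref{lsc} to $\psi=\omega(\|v\|_\infty+v\cdot\zeta)$ and use \eqref{energy}. At
every time,
\[
 \int_{\TT^d}\zeta\cdot J(n)\de x
 \le\liminf_{\delta\searrow0}\int_{\TT^d}\zeta\cdot J(n^\delta)\de x
 +\frac{\|v\|_\infty}\eps\,\cD .
\]
We add $\int\zeta\cdot\kappa(T)\nabla T\de x$ to both sides, take the supremum over
$\zeta$ and integrate in time. Estimate \eqref{estB} follows from Fatou's lemma,
\eqref{flux} and the above bound on $\cD$.

For the corollary, we have $e^{C/\gamma_\eps}(\eps^2+\rho_\eps^2)\to0$, so it
remains to compare the solutions $w^\gamma$ and $w^0$ of the two heat equations.
Since $|A_\gamma-A_0|\le C\gamma$, the energy estimate for their difference reads
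\[
 \frac{\mathrm d}{\mathrm dt}\|w^\gamma-w^0\|^2
 \le C\|\nabla w^0\|_\infty^2\big(\|w^\gamma-w^0\|^2+\gamma^2\big).
\]
As $\nabla w^0$ decays exponentially, $\sup_t\|w^\gamma-w^0\|\le C\gamma$. \qed

\subsection{Proof of Theorem~\ref{thm:pure}}

Let $\gamma=0$ and let $n$ be a strong solution on $[0,\tau]$. Set $f:=n-g$,
extended by zero for $t<0$, and $N:=\sup_{t\le\tau}\|f(t)\|_\infty$. We first show
that, with $C$ independent of $\tau$,
\begin{equation}\label{Linf}
 N\le C\Big(\|f(0)\|_\infty+N^2+\eps^2+\eps^{-d/2}\sup_{t\le\tau}\|f(t)\|\Big).
\end{equation}
The equation for $f$ is
\[
 \eps^2\cT f+\nu_Tf=\cK_Tf+2\cB(g-M_T,f)+\cB(f,f)-\eps^2\cA(g).
\]
By \eqref{split}, \eqref{gprop} and \eqref{resid}, integration along
characteristics gives $|f|\le CN_0+C\cS\cP|f|$, where
\[
 N_0:=\|f(0)\|_\infty+N^2+\eps^2,\qquad
 \cS F(t,x,k):=\int_0^\infty e^{-\nu_*\sigma}
 F(t-\eps^2\sigma,x-\eps\sigma v(k),k)\de\sigma .
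\]
We iterate $m:=2d+4$ times and obtain $|f|\le CN_0+C(\cS\cP)^m|f|$. The value of
$(\cS\cP)^m|f|$ at $(t,x,l_0)$ is
\[
 \int|f|(t-\eps^2\sigma,x-\eps z,l_m)\,e^{-\nu_*\sigma}
 \prod_{j=0}^{m-1}\cP(l_j,\mathrm dl_{j+1})\de\sigma_j,\qquad
 (\sigma,z):=\sum_{j=0}^{m-1}\sigma_j\,(1,v(l_j)).
\]
Let $\Delta$ be the modulus of the determinant of the $d+1$ vectors
$(1,v(l_2)),(1,v(l_4)),\dots,(1,v(l_{2d+2}))$. By Hypothesis~\ref{hyp:2}(d),
$\Delta>0$ almost everywhere. The variables $(l_2,l_4,\dots,l_m)$ have the joint
density $\prod_j\varpi(l_{2j},l_{2j+2})$. By Hypothesis~\ref{hyp:2}(b), these
densities, indexed by $l_0$, form a uniformly integrable family. Hence the set where
\[
 \sigma>L,\qquad\text{or}\qquad\Delta<1/L,\qquad\text{or}\qquad
 \varpi(l_{m-2},l_m)>L
\]
has mass tending to zero as $L\to\infty$, uniformly in $l_0$. We fix $L$,
independently of $\eps$, so that this set contributes at most $N/2$ to
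$C(\cS\cP)^m|f|$. On its complement we change variables from
$(\sigma_2,\sigma_4,\dots,\sigma_{2d+2})$ to $(\sigma,z)$, with Jacobian
$\Delta\ge1/L$. The contribution of the complement is then at most
\[
 C\int_0^L\!\!\int_{|z|\le L\|v\|_\infty}\int_K
 |f|(t-\eps^2\sigma,x-\eps z,l)\de l\de z\de\sigma
 \le C\eps^{-d/2}\sup_{t'\le\tau}\|f(t')\| .
\]
This proves \eqref{Linf}.

Now choose $\eta_1>0$ so small that $N\le\eta_1$ implies $|u|\le\eta/2$ and allows
us to absorb the term $CN^2$ in \eqref{Linf}. For small $\eta_0$, \eqref{prep} and
\eqref{gprop} give $\|f(0)\|_\infty\le\eta_1/2$. As long as $N\le\eta_1$, we are in
case (ii), and \eqref{unif} yields $\|f(t)\|\le C(\rho+\eps^2)$. Since $d\le3$,
estimates \eqref{Linf} and \eqref{prep} then give
\[
 N\le C(\eta_0+\eps^{1/2})\le\eta_1/2,
\]
provided that $\eta_0$ is small. The function $t\mapsto\|f(t)\|_\infty$ is
continuous, because $f\in X_\tau$. It therefore never reaches $\eta_1$, and the
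strong solution is global and bounded. Estimates \eqref{estA} and \eqref{estB}
follow from \eqref{unif} and \eqref{flux} with $\mu=1$, and uniqueness follows from
Theorem~\ref{thm:ws}. \qed

\section{An explicit crystal}\label{sec:ex}

\subsection{Proof of Proposition~\ref{prop:ex}: the resonant surfaces}

Fix a mode $k=(a,p)$ and its position in a triad. Let $k'=(b,q)$ be a second mode
of the triad. The third one, $k''$, then lies in the remaining branch $c$ and is
determined by conservation of the wave vector. The resonance function
$\Phi(k,k'):=\omega_0-\omega_1-\omega_2$ satisfies
$\nabla_q\Phi=\pm(v(k')-v(k''))$. It has the form
\[
 \Phi=-c^\pm+\sum_{i=1}^3r_i^\pm\cos(q^i+\varphi_i),\qquad
 r_i^\pm:=\big|w_{b+i}\pm w_{c+i}\,e^{\mathrm ip^i}\big|\in[1,5],
\]
for suitable phases $\varphi_i$. Here the sign $+$ applies if $k=k_0$, with
$c^+=14-\omega(k)$, and the sign $-$ applies otherwise, with $c^-=\omega(k)$.
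Both constants are positive.

Near a critical point $q_*$, the substitution
$\xi_i=(2r_i^\pm)^{1/2}\sin((q^i-q_*^i)/2)$ turns $\Phi$ into a constant plus
$\sum_i\pm\xi_i^2$. Two of the signs agree. Using polar coordinates in the
corresponding plane, we see that the measure $\delta(\Phi)\de q$ gives mass at most
$C\varrho$ to the ball of radius $\varrho$ around $q_*$. Away from the critical
points it is a smooth surface measure. So its total mass is uniformly bounded, and
it depends weakly continuously on $k$. In particular, the marginals of $\Lambda$
are bounded. The other conditions on $\omega$ and $\Lambda$ in
Hypothesis~\ref{hyp:1} are clear, and so is Hypothesis~\ref{hyp:2}(d).

The measure $\delta(\Phi)\de q$ is nonzero if $\Phi$ changes sign, that is, if
$c^\pm<\sum_ir_i^\pm$. This holds for at least one of the two signs, because
\[
 \sum_i(r_i^++r_i^-)\ge2\sum_i\max\{w_{b+i},w_{c+i}\}=16>14=c^++c^- .
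\]
Thus the continuous function $\cP1$ is positive, which is (a). We also note that
every branch contains modes which can split: at $p=(\pi,\pi,\pi)$ we have
$c^+=1<4=\sum_ir_i^+$.

Call a resonant triad \emph{generic} if its three velocities do not lie on one
line. We claim that, for every $k$ and every line in $\R^3$,
\begin{equation}\label{generic}
 \text{for $\delta(\Phi)\de q$-a.e.\ $q$, the triad is generic and
 $v(k')$, $v(k'')$ avoid the line.}
\end{equation}
The exceptional sets are semialgebraic in $(\cos q^i,\sin q^i)$, so it suffices to
show that their dimension is at most one. For the second property this holds
because $v$ is finite-to-one. If the triad is not generic, there is a point
$[\alpha:\beta]$ of the projective line such that
\[
 \alpha\,w_{b+i}\sin q^i-\beta\,w_{c+i}\sin(\pm p^i\pm q^i)
 =(\alpha-\beta)\,v_i(k),\qquad i=1,2,3 .
\]
The $i$-th equation has at most two solutions $q^i$, unless
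$|\alpha|w_{b+i}=|\beta|w_{c+i}$. The three ratios $w_{b+i}/w_{c+i}$ are distinct.
Hence the solution set is finite for all but finitely many $[\alpha:\beta]$, and
for the remaining ones it is contained in finitely many circles. This proves
\eqref{generic}.

\subsection{Proof of Proposition~\ref{prop:ex}: two successive collisions}

The measure $\cP^2(k,\cdot)$ is a finite sum of images, under $(k',l)\mapsto l$, of
measures
\[
 \delta(\Phi(k,k'))\,\delta(\Phi'(k',l))\de k'\de l
\]
with smooth weights. They are carried by chains of two triads $(k,k',k'')$ and
$(k',l,l')$, and they depend weakly continuously on $k$. Call a chain
\emph{transversal} if both triads are generic and $v(l')$ is not on the line
through $v(k')$ and $v(k'')$. This is an open condition, and by \eqref{generic} it
holds almost everywhere, for each $k$.

At a transversal chain, the gradients of $\Phi$ and $\Phi'$ with respect to $k'$
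are linearly independent. So, if $\chi(k,k',l)$ is smooth and vanishes near the
non-transversal chains, then
\begin{equation}\label{smooth}
 (k,l)\longmapsto\int\chi\,\delta(\Phi)\,\delta(\Phi')\de k'
 \quad\text{is smooth.}
\end{equation}
Let such cut-off functions increase to $1$ on the transversal chains. The mass left
over is continuous in $k$ and decreases to zero, hence uniformly by Dini's theorem.
Consequently, for each $\eta>0$ there is $C_\eta$ such that
$\cP^2(k,S)\le\eta+C_\eta|S|$ for all $k$ and all Borel sets $S$. This is (b).

\subsection{Proof of Proposition~\ref{prop:ex}: collisional invariants}

It remains to prove (c), whose analogue for four-phonon collisions is the subject
of \cite{SpohnInv}. Let $\phi\in L^\infty(K)$ satisfy $[\phi]=0$ $\Lambda$-a.e.

We first show that $\phi$ is smooth. Any mode $k$ belongs to a generic triad
$(k,k',k'')$. Averaging the relation $[\phi]=0$ against a smooth normalized cut-off
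near this triad, we express $\phi$ near $k$ through surface averages of $\phi$ near
$k'$ and $k''$. We express $\phi$ near $k'$ and near $k''$ in the same way. By
\eqref{generic}, the triads in this second step can be chosen so that all resulting
chains are transversal. If the cut-offs have small supports, \eqref{smooth} shows
that near $k$ the function $\phi$ is an integral of itself against a smooth kernel.

The generic triads form a five-dimensional manifold $\cM$, on which $[\phi]=0$ now
holds everywhere. Put $U:=v(k_0)-v(k_1)$ and $V:=v(k_0)-v(k_2)$. These vectors are
linearly independent. The tangent vectors $(z_0,z_1,z_2)$ to $\cM$ are
characterized by
\[
 z_0=z_1+z_2,\qquad U\cdot z_1+V\cdot z_2=0 .
\]
Each of the three projections $\cM\to K$ is a submersion. The tangent planes to
their fibres are
\begin{equation}\label{fibres}
 \{z_0=0,\ z_1\perp U-V\},\qquad\{z_1=0,\ z_2\perp V\},\qquad
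 \{z_2=0,\ z_1\perp U\},
\end{equation}
and together they span the tangent space. On $\cM$, the differential of $[\phi]$ is
a multiple of that of $[\omega]$. This means that there are smooth functions
$\lambda:\cM\to\R$ and $\xi:\cM\to\R^3$ such that
\begin{equation}\label{mult}
 \nabla\phi(k_i)=\lambda\,v(k_i)+\xi,\qquad i=0,1,2 .
\end{equation}

Set $H_i:=\nabla^2\phi(k_i)-\lambda\nabla^2\omega(k_i)$. Differentiating
\eqref{mult} along a tangent vector gives
$H_iz_i=v(k_i)\de\lambda+\mathrm d\xi$. Let $\zeta\ne0$ be orthogonal to $U$ and
$V$. Then $\zeta\cdot v(k_i)$ does not depend on $i$, whence
\[
 H_0\zeta\cdot z_0=H_1\zeta\cdot z_1=H_2\zeta\cdot z_2 .
\]
Inserting the planes \eqref{fibres}, we find that each $H_i\zeta$ is parallel to
two of the vectors $U$, $V$, $U-V$. Therefore $H_i\zeta=0$ and $\det H_i=0$.

If $\nabla^2\omega(k_i)$ is invertible, the equation $\det H_i=0$ leaves at most
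three values of $\lambda$ for a given $k_i$. So $\lambda$ is locally constant on
the corresponding fibre. All three Hessians are invertible on a dense subset of
$\cM$, and hence $\mathrm d\lambda=0$. By \eqref{mult}, $\xi$ is then locally
constant on the fibres, and so $\mathrm d\xi=0$ as well.

We have shown that $\nabla\phi=\lambda v+\xi$ near every mode, with constant
$\lambda$ and $\xi$. Since $v$ is nowhere locally constant, these constants are
uniquely determined, and so they are the same on a whole branch. Integration over
the torus gives $\xi=0$, and \eqref{mult} shows that the three branches share the
same $\lambda$. Thus $\phi=\lambda\omega+c_a$ on the branch $a$. As every branch
contains modes which can split, each $c_a$ is the sum of the other two. It follows
that $c_1=c_2=c_3=0$. \qed

\end{document}
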